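\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\dot v}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
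\DeclareMathOperator{\acl}{acl}

\title[Definable modules and imaginaries in transseries]{Definable modules and imaginaries in the differential field of transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the differential field of transseries, or any closed $H$-field, with constant field $C$. We classify up to isomorphism the definable submodules of $K^n$ over the valuation ring. Apart from explicit summands of rank one, they are described by graded representations of the Lie algebra $C\times t^2C[t]\frac{d}{dt}$. Together with strong density of definable types, this gives elimination of imaginaries in an explicit collection of sorts. We also show that the geometric sorts of valued fields do not suffice.
\end{abstract}

\maketitle

\section*{Introduction}

Hrushovski's approach to elimination of imaginaries \cite{Hru,Joh} has two steps. One finds in each definable set a type which is definable over a code of the set, and one identifies the codes of definable types. Brouette, Cubides Kovacsics and Point \cite{BCP} carried out both steps for closed ordered differential fields, and showed that the type can be given the dimension of the set. There the derivation is generic, and no new sorts are needed. This paper treats ordered differential fields in which derivation and ordering interact as they do for germs of real functions: the \emph{closed $H$-fields} of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}. The basic example is the field $\T$ of transseries.

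Let $K$ be a closed $H$-field, with constant field $C$, valuation ring $\cO$, maximal ideal $\fm$ and valuation $v\colon K^\times\to\Gamma$. By a \emph{module} we mean an $\cO$-submodule of a finite-dimensional $K$-vector space, and by an \emph{ideal} a submodule of $K$. In a valued field, the second step above leads to definable modules. In algebraically closed or real closed valued fields these are direct sums of copies of $K$, $\cO$ and $\fm$, and the geometric sorts suffice \cite{HHM,Mel}. This description depends on the fact that definable chains of balls have non-empty intersection, which fails in $\T$. Indeed, with $\ell_0=x$ and $\ell_{n+1}=\log\ell_n$, the sums
\[
\mu=\ell_1+\ell_2+\cdots,\qquad \lambda=\mu'=\frac1{\ell_0}+\frac1{\ell_0\ell_1}+\cdots,\qquad \omega=-2\lambda'-\lambda^2=\frac1{\ell_0^2}+\frac1{\ell_0^2\ell_1^2}+\cdots
\]
do not belong to $\T$, but their cuts are definable. Our main result determines all the modules that this failure produces, in every rank.

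The cut of $\mu$ makes sense in any $K$. It turns the ring $R=K\{\mu\}$ of differential polynomials in $\mu$ into an ordered valued ring: $P(\mu)$ receives the sign and the value that $P(y)$ has for all $y\in K$ close to the cut. The group $\Gamma$ is an ordered $C$-vector space, and the values $v(y'/y)$ with $vy\neq0$ have a supremum $\xi$ in its completion. Let $e_0=\partial/\partial\mu$, and let $e_1,e_2,\dots$ be the $K$-derivations of $R$ determined by
\begin{equation}\label{eq:rec}
e_j(\mu)=0,\qquad e_j(f')=e_j(f)'-j\lambda\, e_j(f)+e_{j-1}(f)\qquad(j\geq1).
\end{equation}
Over $C$, the $e_j$ span a Lie algebra $\fg\cong C\times t^2C[t]\frac{d}{dt}$, with centre $Ce_0$.

A \emph{datum} is a pair $(V,U)$ of the following kind: $V=\bigoplus_{q\in C}V_q$ is a finite-dimensional representation of $\fg$ over $C$ with $e_jV_q\subseteq V_{q+j}$ and $e_0$ nilpotent, and $U\subseteq V_0$ is a subspace annihilated by $\fg$. We attach to it the module
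\[
M(V,U)\ =\ (V\otimes_CR)^{\fg}\ \cap\ \Big(U\otimes\{f\in R:vf\geq0\}+\sum_qV_q\otimes\{f\in R:vf>q\xi\}\Big).
\]
We also need a list of ideals. Put $\theta_0=\mu$, $\theta_1=\lambda$ and $\theta_2=-\omega/2$. For an initial segment $X$ of $K$, let $\Exp X$ be the ideal generated by the $y\neq0$ with $y'/y\in X$. The \emph{standard} ideals are $0$, $K$, the ideals $\Exp\{y:y<a+b\theta_k\}$ with $a\in K$ and $b\in K^\times$, and, recursively, the ideals $\Exp X$ where $X$ is either end of a coset of a standard ideal. An ideal $J$ is \emph{fluent} if $bJ=J$ for some $b\in K^\times$ with $vb\neq0$.

\begin{mainthm}\label{A}
A submodule of $K^n$ is definable if and only if it is isomorphic to
\[
M(V,U)\oplus J_1\oplus\dots\oplus J_r
\]
for a datum $(V,U)$ and non-zero fluent standard ideals $J_1,\dots,J_r$. The datum is unique up to isomorphism, the $J_i$ are unique up to order and multiplication by elements of $K^\times$, and $M(V,U)$ has rank $\dim V$.
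\end{mainthm}

In particular there are indecomposable definable modules of every rank. The elements $\theta_0,\theta_1,\theta_2$ correspond to the generators $e_0,e_1,e_2$ of $\fg$. The relations of $\fg$ determine which successive extensions of ideals are definable.

The images of the modules of Theorem \ref{A} under $K$-linear embeddings into $K^n$ form countably many $\emptyset$-definable families. The parameters are the matrix of the embedding, the degrees and matrices of the datum, and the coefficients occurring in the $J_i$. We call the sorts of codes for these families the \emph{standard sorts}.

\begin{mainthm}\label{B}
Closed $H$-fields, and $\T$ in particular, eliminate imaginaries in the standard sorts. Every imaginary is interdefinable with a single element of a standard sort.
\end{mainthm}

Existentially closed valued differential fields, in the sense of Scanlon, need only the geometric sorts \cite{Rid}. For transseries this is false.

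\begin{mainthm}\label{C}
Let $J=\{y\in K:vy>\xi/2\}$. Even with parameters, there is no definable injection of $K/J$ into a finite disjoint union of products of geometric sorts.
\end{mainthm}

We do not claim that the list of standard sorts is irredundant.

Earlier results on imaginaries in topological differential fields concern generic derivations \cite{BCP,CP,FK,FKM} or derivations which do not decrease the valuation \cite{Rid}. Our passage from Theorem \ref{A} to Theorem \ref{B} follows the established pattern. The density of definable types (Proposition \ref{density}) is the strong form introduced in \cite{BCP}, and its proof adapts Rideau's construction of types one formula at a time \cite{Rid}. Coding types by valued vector spaces is due to Hrushovski and Johnson, and modules serve as sorts in \cite{HHM,HR,Vic}. Non-geometric imaginaries of a different origin were found in \cite{HHM2}. The main work is the proof of Theorem \ref{A}, which starts from the quantifier elimination of \cite{ADH}. A Lie algebra of formal vector fields also appears in \cite[Chapter 12]{ADH}, in connection with compositional conjugation. The $\theta_k$ are versions of the classical cocycles $\log f'$, $f''/f'$ and the Schwarzian (see \cite{Fuk}), and the definition of $M(V,U)$ imitates Fontaine's use of period rings.

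Section \ref{s:prelim} collects the facts we use. In Section \ref{s:R} we express the distance from an element of $R$ to $K$ in terms of the $e_j$. Section \ref{s:limits} shows that certain cuts omitted by $R$ determine complete types, and classifies the definable ideals. Theorem \ref{A} is proved in Section \ref{s:modules}, Theorem \ref{B} in Section \ref{s:EI} and Theorem \ref{C} in Section \ref{s:geom}.

\section{Preliminaries}\label{s:prelim}

Definable means definable with parameters, and $\dcl$ and $\acl$ include imaginaries. We write $f\preceq g$, $f\prec g$, $f\asymp g$ and $f\sim g$ for $vf\geq vg$, $vf>vg$, $vf=vg$ and $f-g\prec g$ respectively. We put $f^\dagger=f'/f$ and denote the derivation by $\partial$. The letter $\eps$ always ranges over $\Gamma^{>0}$.

\subsection{Cuts and modules}
A \emph{cut} of an ordered set is an initial segment. An element of a larger ordered set \emph{realizes} the cut if it lies strictly between the segment and its complement. A non-empty convex set has two \emph{ends}, which are cuts. Borrowing words from \cite{ADH}, we call a cut of $\Gamma$ \emph{fluent} if it is invariant under a non-zero translation, and \emph{jammed} otherwise. An ideal $J$ is fluent or jammed according as the cut $\Gamma\setminus vJ$ is.

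Let $\one_1,\dots,\one_n$ be the standard basis of $K^n$, and identify $K^i$ with the span of $\one_1,\dots,\one_i$. The \emph{diagonal} of a module $M\subseteq K^n$ is $(J_1,\dots,J_n)$, where $J_i$ is the set of $i$-th coordinates of elements of $M\cap K^i$. Nested modules with the same diagonal are equal. We write $\mathrm U_n$ for the group of upper unitriangular matrices.

\subsection{Closed $H$-fields}
A closed $H$-field is an $\omega$-free newtonian Liouville closed $H$-field \cite{ADH}. It is real closed, $\cO=C\oplus\fm$ is the convex hull of $C$, and each element is both a derivative and a logarithmic derivative. Beyond this we use the following facts.

\begin{fact}[{\cite[Sections 6.5, 9.1, 9.2, 10.5, 11.8]{ADH}}]\label{couple}
The rule $\psi(vf)=v(f^\dagger)$ defines a map on $\Gamma\setminus\{0\}$, which is constant on archimedean classes and satisfies $\psi(\alpha)-\psi(\beta)=o(\alpha-\beta)$ for $\alpha\ne\beta$. The map $\alpha\mapsto\alpha+\psi(\alpha)$ is an increasing bijection $\Gamma\setminus\{0\}\to\Gamma$, and sends $\Gamma^{<0}$ onto the image $\Psi$ of $\psi$. For $f,g\neq0$,
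\[
f\prec g\Rightarrow f^\dagger<g^\dagger,\qquad f\asymp1\Leftrightarrow v(f^\dagger)\notin\Psi,\qquad f\preceq1\Leftrightarrow v(f')\notin\Psi .
\]
\end{fact}

Thus if $v\phi\in\Psi$, the derivation $\delta=\phi^{-1}\partial$ maps $\cO$ into $\fm$. Writing $y=\pm t^{2i}$, respectively $\delta y=-y^2\delta(1/y)$, we get
\begin{equation}\label{eq:small}
vy\geq0\ \Rightarrow\ v(\delta^iy)\geq vy/2,\qquad\qquad vy<0\ \Rightarrow\ v(\delta y)>2vy .
\end{equation}
Define $\chi\colon K\to\Gamma$ by $\chi(a)=vy$, where $y^\dagger=-a'$; in $\T$ this is $v(e^{-a})$. It induces a $\emptyset$-definable isomorphism of ordered groups $K/\cO\to\Gamma$, which makes $\Gamma$ an ordered $C$-vector space. Put
\[
\Lambda=\{-y^\dagger:vy\in\Psi\},\qquad\Omega=\{-2y'-y^2:y\in K\}.
\]

\begin{fact}\label{QE}\
\begin{enumerate}
\item The theory of closed $H$-fields is model complete, and $\Lambda$ and $\Omega$ are cuts. Every formula is equivalent to a Boolean combination of formulas $P>0$, $P\preceq Q$, $P\in\Lambda Q$ and $P\in\Omega Q$, with $P,Q$ differential polynomials \textup{(\cite[Chapter 16]{ADH}, \cite[Section 3]{ADHdim})}.
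\item On a given ordered valued differential field, its closed $H$-field extensions induce at most two pairs $(\Lambda,\Omega)$ \textup{\cite[Section 16.3]{ADH}}.
\item Definable subsets of $C$ are semialgebraic, and $K$ has no proper differentially algebraic $H$-field extension with constant field $C$ \textup{\cite[16.0.2, 16.0.3]{ADH}}.
\item The differential-algebraic dimension of definable sets is definable in families and satisfies $\dim(X\cup Y)=\max(\dim X,\dim Y)$ \textup{\cite{ADHdim}}.
\end{enumerate}
\end{fact}

Throughout, $L$ is a $|K|^+$-saturated elementary extension of $K$. An element $z\in L$ is \emph{immediate} if $v(z-K)$ has no largest element. Then $v(z-K)$ is a cut of $\Gamma$, and the realizations of the cut of $z$ over $K$ are the $y$ with $v(y-z)>v(z-K)$.

\begin{fact}[{\cite[11.4.8 and 14.0.2]{ADH}}]\label{ndeg}
Let $z$ be immediate and $0\neq P\in K\{Y\}$. There are $a,g,\phi\in K$ with $z-a\asymp g$, $v\phi\in\Psi$ and $P(a)\ne0$ such that, for $\delta=\phi^{-1}\partial$,
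\[
P(a+gY)=P(a)\big(1+Q(Y,\delta Y,\dots,\delta^rY)\big),
\]
where $Q$ is a polynomial with coefficients in $\fm$. In the notation of \cite{ADH}, $Z(K,z)=\emptyset$.
\end{fact}

The last fact is needed only for Theorem \ref{C}.

\begin{fact}[{\cite[Sections 11.7, 13.6, 14.5]{ADH}}]\label{closure}
Let $F\subseteq L$ be a differential field which is an immediate extension of $K$ and omits the cut $\Omega(K)$. Then $F$ is $\omega$-free. It is contained in a closed $H$-field $K_1\subseteq L$ of the same cardinality, with constant field $C$, which is differentially algebraic over $F$ and such that $\Gamma^{>0}$ is coinitial in $\Gamma_{K_1}^{>0}$.
\end{fact}

\subsection{The element $\mu$}
Let $\Delta=\{\alpha\in\Gamma_L:|\alpha|<\eps\text{ for all }\eps\}$. Let $\dv\colon L^\times\to\Gamma_L/\Delta$ be the corresponding coarsening of $v$, and $\dot\cO$ its valuation ring. It agrees with $v$ on $K$. Write $f\approx g$ if $\dv(f-g)>\dv g$. Since $\dot\cO=\chi^{-1}(\Delta)$, the group $\Gamma_L/\Delta$ is an ordered $C$-vector space. The $\eps$ are coinitial among its positive elements. Let $\widehat\Gamma$ be the closure of $\Gamma$ in it. Every jammed cut of $\Gamma$ has a supremum in $\widehat\Gamma$.

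\begin{lemma}\label{log}
If $w\in L$ and $\chi(w)+\Delta\in\widehat\Gamma\setminus\Gamma$, then $w$ is immediate and $\sup v(w-K)=0$.
\end{lemma}
\begin{proof}
For $a\in K$ we have $\chi(w-a)\notin\Delta$, so $\dv(w-a)<0$. Given $b\in K$ with $b>\cO$, some $a\in K$ satisfies $|\chi(w-a)|<\chi(b)$, and then $|w-a|<b$.
\end{proof}

Fix $\ell\in L$ with $\ell>\cO_L$ and $v\ell\in\Delta$. Put
\[
\gamma=\ell',\qquad\delta=\gamma^{-1}\partial,\qquad\xi=\dv\gamma,\qquad\lambda=-\gamma^\dagger,\qquad\omega=-2\lambda'-\lambda^2,
\]
and fix $\mu\in L$ with $\mu'=\lambda$. Let $R=K\{\mu\}\subseteq L$. By Fact \ref{couple}, $\psi(\eps)-\eps<v\gamma<\psi(\eps)+\eps$ for all $\eps$. So $\xi=\sup\Psi$ lies in $\widehat\Gamma$. It is not in $\Gamma$, because $\Psi$ has no maximum and $\Gamma\setminus\Psi$ has no minimum. Hence $\Gamma\cap C\xi=\{0\}$, which we use constantly. As $\chi(\mu)=v\gamma$, Lemma \ref{log} shows that $\mu$ is immediate. Its cut is the $\emptyset$-definable set $\chi^{-1}(\Psi)$, and the set of realizations of this cut is $\mu+\dot\cO$.

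By \eqref{eq:small}, $\delta$ induces a derivation of the residue field of $\dv$, which is non-trivial since $\delta\ell=1$. No non-zero differential polynomial vanishes on all of that field. Therefore, for any polynomial $Q$ over $L$,
\begin{equation}\label{eq:gauss}
\min_{y\in\dot\cO}\dv\,Q(y,\delta y,\dots,\delta^ry)\ =\ \text{the least $\dv$-value of a coefficient of $Q$}.
\end{equation}

For $q\in C$ choose $\gamma^q\in L^{>0}$ with logarithmic derivative $-q\lambda$. Then $\dv(\gamma^q)=q\xi$. Put
\[
\cB_q=\gamma^q\dot\cO,\qquad D_q=\partial+q\lambda,\qquad D_q^k=D_{q+k-1}\cdots D_{q+1}D_q .
\]
The operator $D^k_q$ is monic of order $k$, has coefficients in $R$, and satisfies $D_q^k(\gamma^qy)=\gamma^k\gamma^q\delta^ky$.

A \emph{net} is a family $(x_\eps)$ in $L$, considered as $\eps\to0$. It is \emph{$q$-null} if for each $\alpha\in\Gamma$ with $\alpha<q\xi$ we eventually have $\dv x_\eps>\alpha$. It is \emph{$q$-Cauchy} if the double net $(x_\eps-x_{\eps'})$ is $q$-null, and $z$ is a \emph{$q$-limit} of it if $(x_\eps-z)$ is $q$-null. In that case the set of all $q$-limits is $z+\cB_q$. By \eqref{eq:small}, $D_q$ maps $q$-null nets to $(q+1)$-null nets.

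\subsection{Types}
Say that a differential polynomial $P$ over $L$ is \emph{steady} on a set $B\subseteq L$ if $P=0$, or if there is $b\in K^\times$ with $P(y)\approx b$ for all $y\in B$.

\begin{lemma}\label{imm}
Let $z$ be immediate and let $B$ be the set of realizations of its cut. Every $P\in K\{Y\}$ is steady on $B$. So $K\langle z\rangle$ is an immediate extension of $K$, determined by the cut as an ordered valued differential field. If $v(z-K)$ is fluent, then so is $v(f-K)$ for all $f\in K\langle z\rangle\setminus K$.
\end{lemma}
\begin{proof}
With the notation of Fact \ref{ndeg}, $P(y)\approx P(a)$ for all $y\in B$. Suppose that $v(z-K)$ is invariant under translation by $\eps$. Choose $a_1\in K$ with $v(z-a_1)\geq vg+2\eps$. By \eqref{eq:small}, $v(P(z)/P(a_1)-1)\geq\eps$. Hence for each non-zero $f\in K\langle z\rangle$ there is $b\in K$ with $v(f-b)\geq vf+\eps$. Apply this to all elements of $f-K$.
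\end{proof}

In particular $R$ is a polynomial ring over $K$ in $\mu,\mu',\mu'',\dots$, and each non-zero $f\in R$ satisfies $f\approx b$ for some $b\in K^\times$. So $R$ is the ring described in the introduction.

\begin{lemma}\label{types}\
\begin{enumerate}
\item Let $S\supseteq R$ be a differential subring of $L$. If every $P\in S\{Y\}$ is steady on $B$, then all elements of $B$ have the same type over $S$.
\item If $K\langle z\rangle$ omits the cuts $\Lambda(K)$ and $\Omega(K)$, then $\tp(z/K)$ is determined by the isomorphism type of $z$ over $K$ in the language of ordered valued differential fields.
\item The type $\tp(\mu/K)$ is $\emptyset$-definable.
\end{enumerate}
\end{lemma}
\begin{proof}
In $L$ we have $\lambda+\gamma/\ell=-(\gamma/\ell)^\dagger\in\Lambda$ and $\lambda+2\gamma/\ell=-(\gamma/\ell^2)^\dagger\notin\Lambda$. Also
\[
-2(\lambda+\gamma y)'-(\lambda+\gamma y)^2=\omega-\gamma^2(2\delta y+y^2).
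\]
Taking $y=1/\ell$ gives $\omega+\gamma^2/\ell^2\in\Omega$. Since $\delta y\prec1+y^2$ for all $y$, we get $\omega+\gamma^2\notin\Omega$. As $\dv\ell=0$, it follows for $f\in L$ that
\begin{equation}\label{eq:LO}
\begin{aligned}
&\text{if $\dv(f-\lambda)\neq\xi$, then}&& f\in\Lambda\iff f<\lambda\ \text{ or }\ \dv(f-\lambda)>\xi;\\
&\text{if $\dv(f-\omega)\neq2\xi$, then}&& f\in\Omega\iff f<\omega\ \text{ or }\ \dv(f-\omega)>2\xi .
\end{aligned}
\end{equation}
Now (1) follows from Fact \ref{QE}(1), using the steadiness of $P$, $Q$, $P-\lambda Q$ and $P-\omega Q$. For (2), note that if $f$ does not realize $\Lambda(K)$, then its cut over $K$ decides whether $f\in\Lambda$, and likewise for $\Omega$. For (3), let $b\in K^\times$. By Lemma \ref{imm} and saturation, $P(\mu)\sim b$ if and only if $P(y)\sim b$ on some interval of $K$ with endpoints on both sides of the cut of $\mu$. This is a $\emptyset$-definable condition on $b$ and the coefficients of $P$, and we conclude by \eqref{eq:LO}.
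\end{proof}

\section{The ring $R$ and its derivations}\label{s:R}

\subsection{The Lie algebra}
For $f\in R$, define $e_j(f)\in R$ by expanding the linearization of $f$:
\[
\sum_n\frac{\partial f}{\partial\mu^{(n)}}\,\partial^n=\sum_je_j(f)D_0^j .
\]
The $e_j$ are $K$-derivations, $e_0=\partial/\partial\mu$, and the identity $\partial D_0^j=D_0^{j+1}-j\lambda D_0^j$ gives \eqref{eq:rec}. Let $f=P(\mu)\neq0$. Then $P$ is steady on $\mu+\dot\cO$, and the coefficient of $\delta^jY$ in $P(\mu+Y)$ is $e_j(f)\gamma^j$. So \eqref{eq:gauss} yields the basic estimate
\begin{equation}\label{eq:E}
v(e_jf)+j\xi>vf\qquad(0\neq f\in R,\ j\geq0).
\end{equation}

Give $\mu^{(n)}$ \emph{weight} $n$ and \emph{height} $\max(n,1)$, and extend both additively to monomials. By \eqref{eq:rec}, for $1\leq j\leq n$ the polynomial $e_j(\mu^{(n)})$ lies in $\Q[\mu',\mu'',\dots]$ and is homogeneous of weight $n-j$. Moreover $e_n(\mu^{(n)})=1$, and $e_j(\mu^{(n)})=0$ for $j>n$. Hence $e_j$ lowers weight by $j$ and height by $\max(j,1)$, and $e_0$ commutes with every $e_j$. Also the $e_j$ are dual to a basis of the module of differentials of $R$ over $K$, so their common kernel is $K$.

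Consider a direct sum of copies of $R$ indexed by $q\in C$. Let $D$ map the $q$-th copy to the $(q+1)$-th by $D_q$, and let $e_j$ map the $q$-th copy to the $(q-j)$-th. Let $l_0$ act on the $q$-th copy as $e_0+q$, and put $l_j=e_j$ for $j\geq1$. Since $e_j(\lambda)$ is $1$ for $j=1$ and $0$ otherwise, \eqref{eq:rec} gives
\begin{equation}\label{eq:comm}
[e_0,D]=0,\qquad[l_0,D]=D,\qquad[l_j,D]=l_{j-1}\quad(j\geq1).
\end{equation}

\begin{lemma}\label{witt}
For $i,j\geq1$ we have $[e_i,e_j]=c_{ij}e_{i+j}$, where $c_{ij}=(i-j)\frac{(i+j+1)!}{(i+1)!\,(j+1)!}$. These are the structure constants of the vector fields $-\frac{t^{j+1}}{(j+1)!}\frac d{dt}$.
\end{lemma}
\begin{proof}
We show $[l_i,l_j]=c_{ij}l_{i+j}$ for $i,j\geq0$ by induction on $i+j$. For $i=0$ this says $[l_0,l_j]=-jl_j$, which is clear, and $j=0$ is symmetric. For $i,j\geq1$ we have $c_{ij}=c_{i-1,j}+c_{i,j-1}$. So by \eqref{eq:comm} and induction, the $K$-derivation $[e_i,e_j]-c_{ij}e_{i+j}$ commutes with $D$. It kills $\mu$, hence every $\mu^{(n)}$.
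\end{proof}

\subsection{The distance to $K$}
List the monomials as $\fn_0=1,\fn_1,\fn_2,\dots$ in order of non-decreasing height. Let $w_s$ be the weight of $\fn_s$, and put $R_s=K\fn_0+\dots+K\fn_s$. Fix a net $(m_\eps)$ in $K$ with $0$-limit $\mu$. A \emph{word} of weight $w$ is a non-empty product $e_{j_1}\cdots e_{j_k}$ with $j_1+\dots+j_k=w$.

\begin{lemma}\label{filt}
Let $s\geq1$.
\begin{enumerate}
\item There is a $\Q$-linear combination $E_s$ of words of weight $w_s$ such that, for $f\in R_s$, $E_sf$ is the coefficient of $\fn_s$ in $f$.
\item There is a $w_s$-null net in $\fn_s+R_{s-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $h$ be the height of $\fn_s$. The words which lower height by $h$ kill all monomials of smaller height. They act as linear forms on the $\Q$-span of the monomials of height $h$. These forms have no common non-trivial zero, because the common kernel of the $e_j$ is $K$. So they span the dual space. Such a word of weight $w$ vanishes on the monomials of height $h$ and weight different from $w$, so only words of weight $w_s$ are needed.

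(2) Put $y_0=\mu-m_\eps$ and $y_{j+1}=y_j'+jm_\eps'y_j$. Then $y_j-\mu^{(j)}$ has smaller height than $\mu^{(j)}$. We have $y_1=D_0y_0$ and $y_{j+1}=D_jy_j-jy_1y_j$, so $y_j$ is $j$-null by induction. Take the product of the $y_j$ corresponding to $\fn_s$.
\end{proof}

For $f\in R$ put $d(f)=\min_j\big(v(e_jf)+j\xi\big)\in\widehat\Gamma\cup\{\infty\}$.

\begin{proposition}\label{dist}
Let $f\in R\setminus K$. Then $\sup v(f-K)=d(f)$, and the supremum is not attained. There are $k\in\{0,1,2\}$, $a\in K$ and $b\in K^\times$ such that $v(f-a-b\theta_k)>d(f)=vb+k\xi$.
\end{proposition}
\begin{proof}
By \eqref{eq:E}, $v(f-a)<d(f-a)=d(f)$ for all $a\in K$. Conversely, let $\alpha\in\Gamma$. We show by induction on $s$ that if $f\in R_s$ and $d(f)>\alpha$, then $v(f-a)>\alpha$ for some $a\in K$. This is trivial for $s=0$. For $s\geq1$, the coefficient $c=E_sf$ satisfies $vc+w_s\xi\geq d(f)$ by \eqref{eq:E}. Lemma \ref{filt}(2) gives $g\in c\fn_s+R_{s-1}$ with $vg>\alpha$. Then $d(g)>\alpha$, and the induction hypothesis applies to $f-g$.

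As $\Gamma\cap C\xi=\{0\}$, the minimum defining $d(f)$ is attained at a unique index $k$. If $k\geq3$, then $e_k$ is a rational multiple of $[e_1,e_{k-1}]$, and \eqref{eq:E} gives $v(e_kf)+k\xi>d(f)$. So $k\leq2$. The linearizations of $\theta_0$, $\theta_1$ and $\theta_2=\lambda'+\lambda^2/2$ are $1$, $D_0$ and $D_0^2$. Thus $e_k\theta_k=1$, and $e_j\theta_k=0$ for $j\neq k$. If $b\in K$ satisfies $b\sim e_kf$, then $d(f-b\theta_k)>d(f)$, and the first part provides $a$.
\end{proof}

In particular $\lambda$ and $\omega$ are immediate, and $v(\lambda-K)$ and $v(\omega-K)$ are jammed, with suprema $\xi$ and $2\xi$. By \eqref{eq:LO}, the cuts of $\lambda$ and $\omega$ over $K$ are $\Lambda(K)$ and $\Omega(K)$.

\begin{corollary}\label{three}
Suppose that a net in $K$ has a $q$-limit in $R$. Then it has a $q$-limit in $K$ if $q\notin\{0,1,2\}$, and in $K+C\theta_q$ otherwise.
\end{corollary}
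\begin{proof}
A $q$-limit $f\in R$ satisfies $d(f)\geq q\xi$. If the inequality is strict, then $f\in K+\cB_q$. Otherwise $k=q$ and $vb=0$ in Proposition \ref{dist}, and its proof allows us to take $b\in C$.
\end{proof}

\section{Limits and definable cuts}\label{s:limits}

\subsection{Limits in $R$}
The next proposition says that if a derivative of a net converges in $R$, then so does the net. It is the reason why no ring larger than $R$ is needed.

\begin{proposition}\label{inj}
Let $z$ be a $q$-limit of a net in some $R_s$. If $D_q^kz\in R+\cB_{q+k}$ for some $k$, then $z\in R+\cB_q$.
\end{proposition}
\begin{proof}
Let $N_q$ be the $C$-vector space of $q$-Cauchy nets contained in some $R_s$, modulo those having a $q$-limit in $R$. The operator $D$ induces maps $N_q\to N_{q+1}$, and by \eqref{eq:E} each $e_j$ induces maps $N_q\to N_{q-j}$. They satisfy \eqref{eq:comm}. Let $N^0\subseteq\bigoplus_qN_q$ be the graded subspace of elements killed by a power of $D$. We must show that $N^0=0$.

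Suppose not. By \eqref{eq:comm}, the iterated commutators of $e_j$ with $D$ eventually vanish, so $e_jN^0\subseteq N^0$. Since the $e_j$ lower height, there is a non-zero $x\in N^0\cap N_q$, for some $q$, which is killed by every $e_j$. For $k\geq1$, \eqref{eq:comm} gives
\[
e_kD^kx=\sum_{i=0}^k\binom kiD^{k-i}l_{k-i}x=l_0x=qx .
\]
Taking $k$ large, we get $q=0$. By \eqref{eq:comm} again, $Dx\in N^0\cap N_1$ is then killed by every $e_j$. The same computation, now in degree $1$, shows that $Dx=0$.

Represent $x$ by a net $(x_\eps)$ in $R_s$ with $s$ minimal, and suppose that $s\geq1$. The coefficients $c_\eps=E_sx_\eps\in K$ have a $(-w_s)$-limit in $R$, because $E_sx=0$. If $w_s>0$, they have such a limit $a\in K$ by Corollary \ref{three}. If $w_s=0$, then $\fn_s=\mu^p$ for some $p$, and they have a $0$-limit $a+c\mu$ with $a\in K$ and $c\in C$. In this case add to $(x_\eps)$ the net
\[
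\tfrac c{p+1}\big((\mu-m_\eps)^{p+1}-\mu^{p+1}\big).
\]
This net lies in $R_s$ and has a $0$-limit in $R$, and its coefficient of $\mu^p$ is $-cm_\eps$. So in both cases we may assume that $(c_\eps)$ has a $(-w_s)$-limit $a\in K$. Subtracting $a\fn_s$, we may assume that $a=0$. The product of $(c_\eps)$ with the net of Lemma \ref{filt}(2) is then $0$-null, and subtracting it gives a representative of $x$ in $R_{s-1}$. This contradicts minimality.

So $x_\eps\in K$. As $Dx=0$, Corollary \ref{three} shows that $(x_\eps')$ has a $1$-limit $a'+c\lambda$ with $a\in K$ and $c\in C$. Thus $y_\eps=x_\eps-a-c\mu$ has $1$-null derivative. If $\alpha\in\Gamma^{<0}$, then $vy_\eps\leq\alpha$ implies $v(y_\eps')\leq\alpha+\psi(\alpha)\in\Psi$, which eventually fails. Hence $(y_\eps)$ is $0$-null and $x=0$, a contradiction.
\end{proof}

\begin{lemma}\label{taylor}
Let $S\supseteq R$ be a differential subring of $L$ in which each non-zero $f$ satisfies $f\approx b$ for some $b\in K^\times$. Let $z$ be a $q$-limit of a net in $S$, and suppose that $D_q^kz\notin S+\cB_{q+k}$ for all $k\geq0$. Then every $P\in S\{Y\}$ is steady on $z+\cB_q$. If $P\notin S$, then $\sup\dv(P(z)-S)\in\Gamma+(q+k)\xi$ for some $k\in\N$.
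\end{lemma}
\begin{proof}
Write $P$ as a polynomial over $S$ in the variables $Y_j=D_q^jY$. We use induction on its total degree, and may assume that $P\notin S$. For a multi-index $\mathbf i$, let $P_{\mathbf i}$ be the corresponding divided partial derivative, and put
\[
\alpha_{\mathbf i}=\dv P_{\mathbf i}(z)+\sum_ji_j(q+j)\xi .
\]
For first derivatives write $P_j=\partial P/\partial Y_j$ and $\alpha_j$. By induction, each $P_j$ is steady on $z+\cB_q$. So the finite $\alpha_j$ lie in distinct cosets of $\Gamma$. Let $\alpha_k$ be the least one, and take $b\in K^\times$ with $P_k(z)\approx b$. Applying \eqref{eq:gauss} to $P_j(z+\gamma^qY)-P_j(z)$ for each non-zero $P_j$, we find that $\alpha_{\mathbf i}>\alpha_k$ whenever $|\mathbf i|\geq2$. By Taylor's formula, every $q$-null net $(y_\eps)$ therefore eventually satisfies
\begin{equation}\label{eq:taylor}
\dv\big(P(z+y_\eps)-P(z)-bD_q^ky_\eps\big)>\alpha_k .
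\end{equation}
We may take $z+y_\eps\in S$. This gives $r\in S$ with $\dv\big(P(z)-b(D_q^kz-r)\big)>\alpha_k$.

Now $D_q^kz$ is a $(q+k)$-limit of a net in $S$ and lies outside $S+\cB_{q+k}$. So $\dv(P(z)-S)$ has supremum $\alpha_k=vb+(q+k)\xi$, and it is not attained. Hence $\dv P(z)<\alpha_k$, and $P(z)\approx f$ for some non-zero $f\in S$. Finally, for $y\in\cB_q$, \eqref{eq:taylor} applied to a constant net gives $\dv(P(z+y)-P(z))\geq\alpha_k$. So $P$ is steady.
\end{proof}

Together with Proposition \ref{inj} and Lemma \ref{types}(1), this gives:

\begin{corollary}\label{complete}
Let $z\notin R+\cB_q$ be a $q$-limit of a net in some $R_s$. Then Lemma \ref{taylor} applies with $S=R$, and all elements of $z+\cB_q$ have the same type over $R$.
\end{corollary}

\subsection{The case $n=1$}
Suppose that a definable cut $X\neq\emptyset,K$ has no maximum and that $K\setminus X$ has no minimum. By saturation, $X$ has realizations both inside and outside $X(L)$. So it does not determine a complete type. This is how definability will be used.

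\begin{proposition}\label{cuts}\
\begin{enumerate}
\item The supremum of a definable jammed cut of $\Gamma$ lies in $\Gamma+C\xi$.
\item If $z$ is immediate and its cut is definable, then it is the cut of $a+b\theta_k$ for some $a\in K$, $b\in K^\times$ and $k\leq2$. In particular $v(z-K)$ is jammed.
\item Every other definable cut of $K$ is an end of a coset of a definable ideal.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $z$ be as in (2). If $v(z-K)$ were fluent, then $K\langle z\rangle$ would omit $\Lambda(K)$ and $\Omega(K)$ by Lemma \ref{imm}. The cut of $z$ would then determine its type, by Lemma \ref{types}(2). So $v(z-K)$ is jammed. Suppose that its supremum lies in $\Gamma+C\xi$. After multiplying $z$ by an element of $K^\times$, the supremum is some $q\xi$, and the set of realizations of the cut is $z+\cB_q$. This set meets $R$ by Corollary \ref{complete}, and Proposition \ref{dist} gives the conclusion of (2). So (2) will follow from (1).

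Let $\alpha\in\widehat\Gamma\setminus\Gamma$ have a definable cut, and take $w\in L$ with $\chi(w)+\Delta=\alpha$. The cut of $w$ is definable. By Lemma \ref{log}, the case just treated applies to $w$. So $w\in R+\dot\cO$, and by Corollary \ref{three}, $w\in a+c\mu+\dot\cO$ with $a\in K$ and $c\in C$. Hence $\alpha=\chi(a)+c\xi$.

For (3), let $z$ realize the cut, and let $a\in K$ maximize $v(z-a)$. If $v(z-a)\notin\Gamma$, the cut is an end of $a+\{y\in K:y\prec z-a\}$. Otherwise let $z-a\asymp b\in K$. The cut of $(z-a)/b$ is invariant under $\fm$ and lies between the ends of $\cO$. Its trace on $C$ is semialgebraic, so it is an end of $\cO$ or of some $c+\fm$. In all cases the ideal is definable, being the stabilizer of the cut.
\end{proof}

The following lemma is a variant of an argument in \cite[Section 16.1]{ADH}.

\begin{lemma}\label{nested}
Let $u_i\in L^\times$ and $a_i\in K$ satisfy $u_{i+1}=u_i^\dagger-a_i$ for all $i\in\N$. Suppose that each $\beta_i=vu_i$ realizes a fluent cut of $\Gamma$. Then the cut of $u_0$ over $K$ determines its type.
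\end{lemma}
\begin{proof}
The cut of $u_i$ determines its sign. By fluency, it also forces $vu_i$ to realize the cut of $\beta_i$. By Fact \ref{couple}, this in turn determines the cut of $u_{i+1}$. So, starting from any realization of the cut of $u_0$, the same recursion produces a sequence which satisfies the hypotheses and realizes the same cuts. We show that these cuts determine the ordered valued differential field $K\langle u_0\rangle=K(u_0,u_1,\dots)$.

Write $a_i=b_i^\dagger$ and $\alpha_i=vb_i$, so that $\beta_{i+1}=\psi(\beta_i-\alpha_i)$. Since $\beta_{i+1}\notin\Gamma$, the archimedean class of $\beta_i-\alpha_i$ does not meet $\Gamma$. Thus the cut of $\beta_i$ is an end of $\alpha_i+H_i$, where $H_i=\{\eta\in\Gamma:\eta=o(\beta_i-\alpha_i)\}$. The group $H_i$ is the stabilizer of this cut, so it contains some $\eta\neq0$. Then $\beta_{i+1}-\psi(\eta)=o(\beta_i-\alpha_i)$. As $\beta_{i+1}-\alpha_{i+1}$ and $\alpha_{i+1}-\psi(\eta)\in\Gamma$ have different archimedean classes, we get
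\[
\beta_{i+1}-\alpha_{i+1}=o(\beta_i-\alpha_i).
\]
If $i<j$ and $\beta_i,\beta_j$ have the same cut, then $\alpha_i+H_i=\alpha_j+H_j$, and $\beta_j$ lies strictly between this coset and $\beta_i$. So the $\beta_i$ are distinct and their order is determined.

Let $y=b\prod u_i^{k_i}$, with $b\in K^\times$ and integers $k_i$ not all zero. Then $y^\dagger=a+\sum k_iu_{i+1}$ with $a\in K$. The terms of this sum have distinct values, and the least of these is in $\Psi_L$. So $vy\neq0$, and $vy<0$ exactly when the dominant term is positive. Hence the $\beta_i$ are linearly independent over $\Gamma$, and the ordered group they generate over $\Gamma$ is determined. So is the ordered valued field $K(u_0,u_1,\dots)$, whose derivation is given by $u_i'=u_i(a_i+u_{i+1})$.

Finally let $f=P/Q\notin K$, with $P,Q\in K[u_0,u_1,\dots]$. Choose $a\in K$ such that the dominant monomial of $Q$ does not occur in $P-aQ$. Then $v(f-a)\notin\Gamma$, so $f$ is not immediate. Thus Lemma \ref{types}(2) applies.
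\end{proof}

\begin{proposition}\label{ideals}
The definable ideals are exactly the standard ideals. Every definable jammed ideal is a scalar multiple of $\cO$ or of $I_q=\{y\in K:vy>q\xi\}$ for some $q\in C$.
\end{proposition}
\begin{proof}
The second statement is Proposition \ref{cuts}(1), and standard ideals are clearly definable. Note that $I_1=\{y^\dagger:y\asymp1\}$ is standard, since it equals $\Exp\{y:y<-\lambda\}$.

Suppose that $J_0$ is definable and not standard. The set $X_0=\{y^\dagger:0\neq y\in J_0\}$ is a definable cut with $J_0=\Exp X_0$. By Proposition \ref{cuts}, it is an end of a coset $a_0+J_1$, where $J_1$ is definable and not standard. Being the stabilizer of $X_0$, the ideal $J_1$ equals $\{b^\dagger:bJ_0=J_0\}$. As $J_1\neq I_1$, the ideal $J_0$ is fluent. Iterating, we obtain fluent ideals $J_i$ and elements $a_i$ for all $i$.

Let $u_0$ realize an end of $J_0$, and put $u_{i+1}=u_i^\dagger-a_i$. Inductively, $u_i$ realizes an end of $J_i$ and $vu_i$ realizes the cut $\Gamma\setminus vJ_i$. By Lemma \ref{nested}, the cut of $u_0$ determines a complete type. This contradicts its definability.
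\end{proof}

\section{Definable modules}\label{s:modules}

\subsection{Splitting over $R$}
We first show that a definable module becomes a direct sum of ideals over $R$.

\begin{lemma}\label{step}
Let $W\supseteq K$ be a finite-dimensional $K$-subspace of $R$, and let $z\in L$ be such that $v(z-W)$ has no maximum. Put $B=\{y\in L:v(y-z)>v(z-W)\}$. Suppose that an $R$-definable cut $X$ of $L$ and its complement both meet $B$. Then $B$ meets $R$.
\end{lemma}
\begin{proof}
Identify $W$ with some $K^m$. The convex set $B$ does not meet $W$, so $\{w\in W:w<z\}=X\cap W$. This set is definable in $K$ by Lemma \ref{types}(3). For each $w\in W$ we have $z-w\sim a$ for some $a\in K^\times$. So for $b\in K^{>0}$, the condition $z-w\preceq b$ holds if and only if $w-cb<z<w+cb$ for some $c\in C$. Therefore the family of sets $N_b=\{w\in W:z-w\preceq b\}$ is definable, and so is the cut $\Sigma=v(z-W)$ of $\Gamma$.

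Suppose that $\Sigma$ is fluent. The $N_b$ with $vb\in\Sigma$ form a chain with empty intersection, and $N_b$ is a coset of $bW_0$, where $W_0=W\cap\cO_L$. Try to choose a point of the intersection one coordinate at a time. At the step where this fails, we obtain an ideal $J$ and a definable chain of cosets $a_b+bJ\subseteq K$, for $vb\in\Sigma$, with empty intersection. A point $z_1\in L$ lying in all the $a_b+bJ(L)$ is immediate and has a definable cut. But $v(z_1-K)=\bigcup_{vb\in\Sigma}(\Gamma\setminus v(bJ))$ is fluent, contrary to Proposition \ref{cuts}(2).

So $\Sigma$ is jammed. By Proposition \ref{cuts}(1) we may rescale so that $\sup\Sigma=q\xi$. Then $z$ is a $q$-limit of a net in $W$, and $B=z+\cB_q$. Corollary \ref{complete} shows that $B$ meets $R$.
\end{proof}

Put $\cO_R=R\cap\cO_L$. For a definable ideal $J$ we have $J(L)\cap R=J\cO_R$.

\begin{proposition}\label{split}
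Let $M\subseteq K^n$ be a definable module with diagonal $(J_1,\dots,J_n)$, and put $\cL=\bigoplus_iJ_i\cO_R\one_i$. There is $u\in\mathrm U_n(R)$ such that $M(L)\cap R^n=u\cL$.
\end{proposition}
\begin{proof}
It suffices to find columns $u_i\in\one_i+R^{i-1}$ with $J_iu_i\subseteq M(L)$. Indeed, if $x\in M(L)\cap R^i$, then $x_i\in J_i\cO_R$, and $x-x_iu_i\in M(L)\cap R^{i-1}$.

Suppose that $u_1,\dots,u_{n-1}$ have been found. We may assume that $J_n\neq0$. We choose the coordinates $z_n=1,z_{n-1},\dots,z_1\in R$ of $u_n$ successively. The requirement at stage $k$ is that, for all $c\in J_n$, the tuple $c(z_k,\dots,z_n)$ lies in the projection $M_k$ of $M(L)$ to the coordinates $k,\dots,n$. Given $z_{k+1},\dots,z_n$, put
\[
B_c=\{z\in L:c(z,z_{k+1},\dots,z_n)\in M_k\}\qquad(c\in L^\times).
\]
These sets form an $R$-definable chain, and each is empty or a coset of $c^{-1}J_k(L)$. We must show that $B=\bigcap_{0\neq c\in J_n}B_c$ meets $R$.

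Let $0\neq c\in J_n$, and take $m\in c^{-1}M$ with $m_n=1$. There are unique $y_i\in R$ such that $x=m+\sum_{k<i<n}y_iu_i$ ends with the coordinates $z_{k+1},\dots,z_n$. By hypothesis, some $x^*\in c^{-1}M(L)$ ends with the same coordinates. The vector $x^*-m-\sum_{l>i}y_lu_l$ lies in $L^i$ and has $i$-th coordinate $y_i$, so descending induction gives $cy_i\in J_i\cO_R$. Hence $x\in c^{-1}M(L)$ and $x_k\in B_c$. Now $x_k$ is an affine function of $m$ whose coefficients lie in $R$ and do not depend on $c$. So a single finite-dimensional $K$-subspace $W\supseteq K$ of $R$ meets all these $B_c$.

Suppose that $B\cap R=\emptyset$, and take $z\in B$ by saturation. Each $w\in W$ lies outside some $B_c$ with $0\neq c\in J_n$, and the points of $B_c\cap W$ are strictly closer to $z$ than $w$ is. So $v(z-W)$ has no maximum, and $B=\{y:v(y-z)>v(z-W)\}$. Let $X$ be the set of $y\in L$ lying below some non-empty $B_c$ with $c\in L^\times$. Each $B_c$ with $0\ne c\in J_n$ properly contains a non-empty $B_{c'}$, and so has points on both sides of it. By saturation, $X$ and its complement both meet $B$. This contradicts Lemma \ref{step}.
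\end{proof}

\subsection{The normal form}
Consider lists $(J_1,\dots,J_n)$ of non-zero definable ideals in which each jammed $J_i$ is either some $I_{q_i}$ or $\cO$. In the latter case put $q_i=0$. Define $\cL$ as above. For $g\in\mathrm U_n(R)$ put
\[
M(g)=gK^n\cap\cL,\qquad A_j=e_j(g)g^{-1}.
\]
The $A_j$ are strictly upper triangular, and $gK^n=\{x\in R^n:e_jx=A_jx\text{ for all }j\}$. If $[e_i,e_j]=c\,e_{i+j}$, then
\begin{equation}\label{eq:flat}
cA_{i+j}=e_i(A_j)-e_j(A_i)-[A_i,A_j].
\end{equation}
Call $g$ \emph{full} if $M(g)$ meets $c\one_k+R^{k-1}$ for all $k$ and all $c\in J_k$. In this case $M(g)$ generates $\cL$ over $\cO_R$, by induction on $k$.

A datum $(V,U)$ has a homogeneous basis which contains a basis of $U$ and in which the $e_j$ act by strictly upper triangular matrices $\rho_j$. To see this, order the degrees decreasingly and use the nilpotence of $e_0$. Attach the ideal $\cO$ to the basis vectors in $U$, and the ideal $I_q$ to the other basis vectors of degree $q$.

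\begin{lemma}\label{integrate}
There is $g\in\mathrm U_n(R)$ with $A_j=-\rho_j$ for all $j$. It is full, and $M(g)=M(V,U)$.
\end{lemma}
\begin{proof}
We construct the $k$-th column $x\in\one_k+R^{k-1}$ from the bottom up. Given $x_l$ for $l>i$, we must solve $e_jx_i=f_j$, where $f_j=-(\rho_jx)_i$. Almost all $f_j$ vanish. As $\rho$ is a representation, $e_af_b-e_bf_a=cf_{a+b}$ whenever $[e_a,e_b]=c\,e_{a+b}$. So the $1$-form on $R$ which takes the value $f_j$ on $e_j$ is closed. It is exact, by the Poincar\'e lemma for polynomial rings. This gives $g$. We have $gK^n=(V\otimes R)^\fg$, so $M(g)=M(V,U)$.

Let $c\in J_k$. If $J_k=\cO$, then $c\one_k\in M(g)$. Otherwise $vc>q_k\xi$, and we start from $x=cg\one_k$. Suppose that $i<k$ and $vx_l>q_l\xi$ for all $l>i$. Since $e_jx_i=-(\rho_jx)_i$ and $\rho_j$ has degree $j$, we get $d(x_i)>q_i\xi$. By Proposition \ref{dist}, adding to $x$ a $K$-multiple of $g\one_i$ makes $vx_i>q_i\xi$. Descending induction on $i$ gives the required element of $M(g)$.
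\end{proof}

Call a matrix $X$ over $R$ \emph{$j$-bounded} if for all $i,k$ and all $c\in J_k$ there is $c'\in J_i$ with
\[
vX_{ik}+j\xi+vc\geq vc'.
\]
Call it \emph{$j$-small} if, for some fixed $\eps$, this holds with $vc'+\eps$ on the right. Thus $X$ is $0$-bounded if and only if $X\cL\subseteq\cL$. The product of an $i$-bounded and a $j$-bounded matrix is $(i+j)$-bounded, and it is $(i+j)$-small if one factor is small. By \eqref{eq:E}, $e_i$ maps $j$-bounded matrices to $(i+j)$-small ones.

Let $X$ be $j$-bounded. If $J_i$ or $J_k$ is fluent, the condition for smallness holds automatically at $(i,k)$. If both are jammed, then $vX_{ik}\geq(q_i-q_k-j)\xi$, and smallness at $(i,k)$ means that this inequality is strict. Equality is possible only if $q_i-q_k=j$. Define the \emph{reduction} $\overline X$ to be the following matrix over $C$: its $(i,k)$ entry is the residue of $X_{ik}$ if $J_i$ and $J_k$ are jammed and $q_i-q_k=j$, and is $0$ otherwise. Then $X-\overline X$ is $j$-small, and $\overline X=0$ if and only if $X$ is $j$-small. So reduction respects sums and products. All this applies equally when the rows and the columns carry different lists of ideals.

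\begin{proof}[Proof of Theorem \ref{A}]
By Lemmas \ref{integrate} and \ref{types}(3), $M(V,U)$ is a definable module of rank $\dim V$. Isomorphisms of modules extend to $K$-linear maps, so every module isomorphic to one in the statement is definable.

\emph{Existence.} Let $M$ be definable. We may assume that it spans $K^n$. After rescaling the coordinates, its diagonal is a list as above, by Proposition \ref{ideals}. Let $g=u^{-1}$, with $u$ given by Proposition \ref{split}. Then $gM=M(g)$, and $g$ is full. For $0\neq c\in J_k$, write $c\one_k=\sum_lr_ly_l$ with $r_l\in\cO_R$ and $y_l\in M(g)$. Applying $e_j-A_j$ gives
\[
-cA_j\one_k=\sum_le_j(r_l)y_l,\qquad\text{where }v(e_jr_l)+j\xi>0 .
\]
So $A_j$ is $j$-bounded. Taking $c=1$, we also see that $\overline{A_j}\one_k=0$ when $J_k=\cO$.

Let $V$ be the $C$-span of the $\one_i$ with $J_i$ jammed, graded by the $q_i$. Let $U$ be the span of those with $J_i=\cO$. Reducing \eqref{eq:flat} shows that $e_j\mapsto-\overline{A_j}$ is a representation of $\fg$ on $V$, and $(V,U)$ is a datum. Apply Lemma \ref{integrate} to it, and use the identity matrix on the remaining coordinates. We obtain $\tilde g\in\mathrm U_n(R)$ with $e_j(\tilde g)=\overline{A_j}\tilde g$, such that $M(\tilde g)$ is the direct sum of $M(V,U)$ and the fluent $J_i$. These ideals are standard by Proposition \ref{ideals}.

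For $h\in\mathrm U_n(K)$, put $X=\tilde ghg^{-1}$. Then $e_j(X)=\overline{A_j}X-XA_j$, that is,
\[
e_j(X_{ik})=(\overline{A_j}-A_j)_{ik}+\sum_{i<l<k}\big((\overline{A_j})_{il}X_{lk}-X_{il}(A_j)_{lk}\big)\qquad(i<k).
\]
We choose the $h_{ik}$, by induction on $k-i$, so that $X-1$ is $0$-small. Suppose that the entries closer to the diagonal satisfy the condition. Then the right-hand side satisfies the condition for $j$-smallness at $(i,k)$, and it vanishes for almost all $j$. By Proposition \ref{dist}, $X_{ik}-a$ satisfies the condition for $0$-smallness for some $a\in K$. Subtracting $a$ from $h_{ik}$ subtracts $a$ from $X_{ik}$, and otherwise changes only entries farther from the diagonal. This completes the induction.

As $X-1$ is $0$-bounded and nilpotent, $X\cL=\cL$. Also $XgK^n=\tilde gK^n$. So $X$ is an isomorphism from $M(g)$ onto $M(\tilde g)$.

\emph{Uniqueness.} Take two isomorphic modules as in the statement, with data $(V,U)$ and $(V^*,U^*)$. By Lemma \ref{integrate} they have the form $M(g)$ and $M(g^*)$, with $g$ and $g^*$ full and with constant matrices $A_j$ and $A_j^*$. An isomorphism between them is given by $X=g^*hg^{-1}$ for some $h\in\mathrm{GL}_n(K)$. Fullness gives $X\cL=\cL^*$. So $X$ and $X^{-1}$ are $0$-bounded, and $\overline X$ is an isomorphism of graded spaces $V\to V^*$. Reducing $e_j(X)=A^*_jX-XA_j$ shows that it commutes with $\fg$. If $J_k=\cO$ and $J_i^*=I_0=\fm$, then $vX_{ik}>0$. So $\overline XU\subseteq U^*$, and equality follows by symmetry.

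Finally, let $\cO'$ be the valuation ring of the fraction field of $R$. Its value group is $\Gamma$, and $\bigoplus J_i\cO'\cong\bigoplus J_i^*\cO'$. The endomorphism rings of the summands are valuation rings, hence local. By the Krull--Schmidt--Azumaya theorem, the two lists of ideals agree up to order and scalars.
\end{proof}

\begin{remark}\label{families}
Let $\dim V=n\geq1$. For $j\geq2$, $e_j$ is a multiple of $(\operatorname{ad}e_1)^{j-2}e_2$. So $\rho_j=0$ for $j>n$, and the data of dimension $n$, with a basis as above, are parametrized by a $\emptyset$-definable semialgebraic set over $C$. By Lemma \ref{filt}(1), the coordinates of the elements of $(V\otimes R)^\fg$ have height at most $n^2$. These elements are therefore the solutions of a finite linear system over $K$. The cuts $q\xi$ are uniformly definable by means of $\chi$. By Lemma \ref{types}(3), the modules $M(V,U)$ of rank $n$ form a $\emptyset$-definable family. This justifies the description of the standard sorts in the introduction.
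\end{remark}

\section{Elimination of imaginaries}\label{s:EI}

In this section $K$ is a monster model and $A\subseteq K^{eq}$ is small.

\subsection{Density of definable types}

\begin{proposition}\label{density}
Every non-empty $A$-definable set $X\subseteq K^m$ belongs to an $A$-definable type over $K$ of dimension $\dim X$.
\end{proposition}
\begin{proof}
Call a definable subset of $X$ \emph{large} if its dimension is $\dim X$. Say that $Y$ \emph{almost contains} $F$ if $F\setminus Y$ is not large. A \emph{base} is a non-empty $A$-definable family $\cF$ of large sets such that the intersection of any two members almost contains a third. It \emph{decides} $Y$ if $Y$ or $X\setminus Y$ almost contains a member of $\cF$.

Let $K_0$ be the structure $(K,+,\cdot,<,\cO,\Lambda,\Omega)$. It expands a real closed field by convex sets, so its theory is weakly o-minimal \cite{BP}. We claim that for each $A$-definable map $f\colon X\to K^n$ and each formula $\varphi(x;t)$ of $K_0$, every base is contained in a base which decides all the sets $f^{-1}(\varphi(K;t))$.

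We use induction on $n$, the case $n=0$ being trivial. Write $x=(x^-,x_n)$. Let $\varphi_i(x;t)$ say that there are no $y_1<\dots<y_i\leq x_n$ at which $\varphi(x^-,y;t)$ is alternately true and false, starting with true. By weak o-minimality, $\varphi$ is a Boolean combination of finitely many $\varphi_i$. So we may assume that $\varphi(x^-,K;t)$ is always an initial segment. Put $Y_t=f^{-1}(\varphi(K;t))$.

By induction we may assume that the given base $\cF$ decides the preimages of the conditions $\varphi(x^-,K;s)\subseteq\varphi(x^-,K;t)$ on $x^-$. Then for all $s,t$, one of $Y_s\setminus Y_t$ and $Y_t\setminus Y_s$ meets some member of $\cF$ in a set which is not large. Add to $\cF$ all sets $F\cap Y_t$, where $F\in\cF$ and $Y_t$ has large intersection with every member of $\cF$. By Fact \ref{QE}(4) the result is a base, and it decides every $Y_t$. This proves the claim.

By Fact \ref{QE}(1), each formula is equivalent to a formula of $K_0$ evaluated at finitely many derivatives of its variables. Starting from $\{X\}$, we thus obtain an increasing sequence of bases such that, for each formula, one of them decides all its instances. The definable sets which almost contain a member of one of these bases form the required type.
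\end{proof}

\begin{corollary}\label{acl}
In $K^{eq}$ we have $\acl(A)=\dcl(A)$.
\end{corollary}
\begin{proof}
An $A$-definable type in the preimage of a finite orbit over $A$ singles out an element of that orbit.
\end{proof}

\subsection{Codes of definable types}
For a definable module $M$, let $[M]$ be a code for its homothety class $\{cM:c\in K^\times\}$.

\begin{lemma}\label{homothety}
The imaginary $[M]$ is algebraic over the codes of the $[M]$-definable modules.
\end{lemma}
\begin{proof}
First let $M=J$ be an ideal other than $0$ and $K$. Then $[J]$ codes the translation class of the cut $\{y^\dagger:0\neq y\in J\}$. If this cut is an end of a coset of $J'$, then $J'$ is $[J]$-definable and determines $[J]$ up to two choices. Otherwise it is the cut of some $a+b\theta_k$. By Proposition \ref{dist}, the cuts of $b\theta_k$ and $b_1\theta_l$ are translates of each other exactly when $k=l$ and $b\sim b_1$. So $[J]$ is interdefinable with $b(1+\fm)$, which is coded by the module $\cO(1,b)+\fm(0,b)$.

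In general, let $(J_1,\dots,J_n)$ be the diagonal of $M$, and let $H\subseteq\Gamma$ be the smallest of the stabilizers of the $vJ_i$. Comparing diagonals, we get $cM=M$ whenever $vc\in H$. If $H=\Gamma$, then $M$ is $[M]$-definable. Otherwise let $\fp=\{c:vc>H\}$. If $\fp J_i\neq J_i$ for some $i$, then $J_i$ is a scalar multiple of the localization $\cO_\fp$. The class of $M$ then has a unique member whose $i$-th diagonal ideal is $\cO_\fp$, and this member codes it.

In the remaining case $\fp M=M$. Choose $J=J_i$ with stabilizer $H$, and put $J^*=\{0\}\cup\{1/c:c\notin J\}$. Then $JJ^*=\{c:J\not\subseteq cJ\}=\fp$. Both $[J]$ and the module $N=J^*M$ are $[M]$-definable. They determine $[M]$, because $(cJ)N=cM$. The first paragraph completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\eta$ be an imaginary, and let $A$ be the set of codes of $\eta$-definable modules. It suffices to show that $\eta\in\dcl(A)$. Indeed, $\eta$ is then interdefinable with the code of a finite product of such modules. This code lies in a standard sort by Theorem \ref{A} and Remark \ref{families}.

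Write $\eta$ as a class of a $\emptyset$-definable equivalence relation on $K^m$. Proposition \ref{density} gives an $\eta$-definable type $p$ in this class. Let $a\in L^m$ realize it. Let $W$ be the $K$-vector space of differential polynomials in $m$ variables of order and degree at most some bound, with its monomial basis. Let $v_0$ be the valuation on $L$ whose ring is the convex hull of $C$. It also extends the valuation of $K$.

Let $w$ be $v$ or $v_0$. The modules $\{P\in W:wP(a)\geq wQ(a)\}$, for $Q\in W$, form an $\eta$-definable family. They fall into finitely many homothety classes, since elements of $L$ with values in distinct cosets of $\Gamma$ are linearly independent over $K$. By Corollary \ref{acl} each class is $\eta$-definable. By Lemma \ref{homothety} and Corollary \ref{acl}, it is then $A$-definable. Hence the relation $wP(a)\geq wQ(a)$ on $W$ is $A$-definable.

Choose $Q_1,\dots,Q_r\in W$ such that the $v_0Q_i(a)$ represent the cosets of $\Gamma$ that occur. If $P(a)\neq0$, then $f=P(a)/(bQ_i(a))$ satisfies $v_0f=0$ for some $i$ and some $b\in K^\times$. The cut of $f$ in $C$ is definable, so it has a supremum $c\in C$, and $v_0(P(a)-cbQ_i(a))>v_0P(a)$. This inequality also holds for the conjugates of $p$ over $A$. So in each conjugate, the signs of the $Q_i$ determine the signs of all $P\in W$. Thus $\{P\in W:P(a)>0\}$ has finitely many conjugates over $A$, and it is $A$-definable.

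As the bound was arbitrary, all conjugates of $p$ over $A$ define the same ordered valued differential field $K\langle a\rangle$. By Fact \ref{QE}(1) and (2), there are at most two of them. Since $p$ determines $\eta$, we get $\eta\in\acl(A)=\dcl(A)$.
\end{proof}

\section{The geometric sorts}\label{s:geom}

The geometric sorts are $K$, the sets of lattices $S_n=\mathrm{GL}_n(K)/\mathrm{GL}_n(\cO)$, and the sets $T_n=\bigsqcup_{s\in S_n}s/\fm s$.

\begin{proof}[Proof of Theorem \ref{C}]
Passing to an elementary substructure which contains the parameters, we may assume that $K$ is countable. We shall find $\eta\in L/J(L)$, not in $K/J$, such that every element of a geometric sort in $\dcl(K\eta)$ belongs to $K^{eq}$. This rules out an injection.

Choose a decreasing sequence of balls in $K$ whose radii increase to $\xi/2$, the $n$-th ball avoiding the $n$-th element of $K$. Let $z\in L$ lie in all of them, and put $\eta=z+J(L)$. By Corollary \ref{three}, $z\notin R+\cB_{1/2}$, so Corollary \ref{complete} applies. All elements of $z+J(L)$ therefore have the same type over $K$. Moreover, each non-zero element $f$ of $S=R\{z\}$ satisfies $f\approx b$ for some $b\in K^\times$, and
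\begin{equation}\label{eq:half}
\sup\dv(f-R)\in\Gamma+(\tfrac12+\N)\xi\qquad\text{for all }f\in S\setminus R.
\end{equation}

Suppose that some $f\in K\langle z\rangle$ realizes $\Omega(K)$. Then $\dv(f-\omega)\geq2\xi$, and the inequality is strict because $f-\omega$ lies in the fraction field of $S$. The same holds when $\ell$ is replaced by a primitive of $\ell^\dagger$, which replaces $\omega$ by $\omega+\gamma^2/\ell^2$. Since $\dv(\gamma^2/\ell^2)=2\xi$, this is a contradiction.

So Fact \ref{closure} provides a countable closed $H$-field $K_1\supseteq K\langle z\rangle$, with value group $\Gamma_1$ say. By model completeness, $\dcl(K\eta)\subseteq K_1^{eq}$. By coinitiality, the same $L$, $\Delta$, $\ell$ and $\mu$ serve for $K_1$ as for $K$. Hence $K_1$ does not meet $\theta_k+\cB_k$ for $k\leq2$. By Lemmas \ref{imm} and \ref{types}(2), the type over $K$ of an immediate element of $K_1$ is then determined by its cut.

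\smallskip
\emph{Claim 1. If $\beta\in\Gamma_1\cap\dcl(K\eta)$, then $\tp(\beta/K)$ has finitely many realizations in $\Gamma_1$.}

If $y$ realizes an end of $J(K_1)$ over $K_1$, then $vy$ realizes the cut of $\xi/2$ in $\Gamma_1$, and $y^\dagger$ realizes the cut of $-\lambda/2$. By Lemma \ref{imm}, $K_1\langle y^\dagger\rangle$ is determined and has value group $\Gamma_1$. So $K_1\langle y\rangle=K_1\langle y^\dagger\rangle(y)$ is determined by the sign of $y$. By Fact \ref{QE}(2), there are at most four types of such elements $y$ over $K_1$.

Write $\beta=h(z)$, where $h$ is $K$-definable and constant on cosets of $J$. Let $\beta^*\in\Gamma_1\setminus\{\beta\}$ realize $\tp(\beta/K)$. Then $h^{-1}(\beta^*)$ meets each of the chosen balls, and it does so outside $z+J$. The radii are cofinal below $\xi/2$ in $\Gamma_1$. By saturation, some $y$ realizing an end of $J(K_1)$ satisfies $h(z+y)=\beta^*$. The type of $y$ over $K_1$ determines $\beta^*$, which proves the claim.

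\smallskip
\emph{Claim 2. We have $\Gamma_1\cap\dcl(K\eta)=\Gamma$.}

Suppose that $u\in K_1^\times$ and $\beta=vu\in\dcl(K\eta)\setminus\Gamma$. We first show that the cut of $\beta$ is fluent. Otherwise $\beta+\Delta\in\widehat\Gamma\setminus\Gamma$. Take $w\in K_1$ with $\chi(w)=\beta$. By Lemma \ref{log}, $w$ is a $0$-limit of a net in $K$. As $w$ is differentially algebraic over $S$, Lemma \ref{taylor} shows that $D_0^kw\in f+\cB_k$ for some $k$ and some $f\in S$. If $f\notin R$, then $\sup\dv(f-R)\geq k\xi$, and the inequality is strict by \eqref{eq:half}. So in any case $D_0^kw\in R+\cB_k$. By Proposition \ref{inj} and Corollary \ref{three}, $w\in K+c\mu+\dot\cO$ with $c\in C$. Here $c\neq0$, since $\beta\notin\Gamma$. Thus $K_1$ meets $\mu+\dot\cO$, a contradiction.

Take $b\in K^{>0}$ such that $vb\neq0$ stabilizes the cut of $\beta$. The elements $(ub^n)^\dagger$, for $n\in\N$, all realize the same cut. If $u^\dagger$ were immediate, they would have the same type over $K$. So would the values $\beta+n\,vb$, contrary to Claim 1. Hence some $a\in K$ maximizes $v(u^\dagger-a)$. This value is not in $\Gamma$, because $K_1$ has the same residue field as $K$. It equals $\psi(\beta-vg)$, where $g\in K^\times$ and $g^\dagger=a$, so it lies in $\dcl(K\eta)$.

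We can therefore repeat the argument with $u^\dagger-a$ in place of $u$, and so on. This produces a sequence as in Lemma \ref{nested} with $u_0=u$. So all the $ub^n$ have the same type over $K$, again contrary to Claim 1.

\smallskip
Let $y\in K_1\cap\dcl(K\eta)$. If $y\notin K$, then $y$ is differentially transcendental over $K$ by Fact \ref{QE}(3), so $z$ is differentially algebraic over $K\langle y\rangle$. All elements of $z+J(L)$ have the same type over $K\eta$. So a non-zero differential polynomial vanishes on this open set, which is impossible by \eqref{eq:gauss}. Hence $y\in K$.

Let $s$ be a $K\eta$-definable lattice. By Claim 2, its diagonal ideals are $b_i\cO_L$ with $b_i\in K$. Through $\chi$, Claim 2 also shows that each $K\eta$-definable coset of $b_k\cO_L$ meets $K$. So, choosing coordinates from the last to the first, we find for each $i$ a vector of $s\cap K^i$ with $i$-th coordinate $b_i$. These vectors form a basis of $s$, so $s\in K^{eq}$. Finally, an element of $s/\fm s$ in $K_1^{eq}$ has coordinates in $C$ with respect to this basis, so it also belongs to $K^{eq}$.
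\end{proof}

\end{document}
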